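\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}
\title{On the Theory of Superfluidity in a Capillary.\\
Lifetime of the Flow and Critical Velocity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We calculate the lifetime of superfluid flow in a wide round capillary for the Villain model with relaxational dynamics, at fixed low temperature and arbitrary viscosity. We prove upper and lower bounds for its logarithm which agree up to a relative error exponentially small in the inverse temperature. The result is an explicit function of the ratio of the velocity to the Feynman velocity. No flicker noise is assumed.
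\end{abstract}

\section{Introduction}

In 1938 Kapitza observed that helium II passes through narrow channels without measurable friction (Kapitza, 1938). In 1955 Feynman attributed the breakdown of this flow to quantized vortices (Feynman, 1955). For a channel of diameter $d$ the corresponding velocity is
\[
v_F=\frac{\hbar}{m_{He}d}\ln\frac d\xi ,
\]
where $\xi$ is the size of the vortex core. In the following decade it was understood that vortices are also created by thermal activation, so that the flow is only metastable (Iordanskii, 1965; Anderson, 1966; Langer and Fisher, 1967).

In (Klimontovich, 2001) the problem is posed as that of a flow without friction in a viscous medium. The superfluid velocity there obeys a diffusion equation. A Langevin source of a special form produces flicker noise and logarithmic residual correlations, and the flow is supposed to persist up to the lifetime $\tau_{life}$ of the installation. This time is an external parameter of the theory. For the critical velocity the estimate $\hbar/m_{He}d$ is given. Two questions are left open:

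1. Does the flow persist when the noise is ordinary thermal noise of fixed intensity?

2. How does its lifetime depend on the diameter, the temperature and the velocity?

We answer both under the following suppositions.

1). The amplitude of the effective wave function has relaxed, and the phase is described by the Villain model on a lattice of step $\xi$ (Villain, 1975). Vortices of all sizes and shapes are allowed.

2). The velocity changes by viscous diffusion with white noise and by local phase slips. Both processes satisfy detailed balance.

3). The capillary is round and periodic along its axis. The parameter $\beta=\rho_S\hbar^2\xi/(m_{He}^2k_BT)$, with $\rho_S$ the superfluid density on the scale $\xi$, is large. It stays fixed as the radius $a=d/2\xi$ tends to infinity.

For the lifetime $\tau$ of a flow with velocity $v$ we obtain
\begin{equation}\label{main}
\ln\tau=\pi\beta\,a\ln a\;\Phi(v/v_F),\qquad
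\Phi(\kappa)=1+\frac{\arctan\kappa}{\kappa}-\kappa\arctan\frac1\kappa ,
\end{equation}
with relative error at most $e^{-\beta/10}$. The exact statement is in Section \ref{statement}.

\section{Superfluid flow in a capillary}

\subsection{Vortex nucleation. Earlier estimates of the barrier}

The Iordanskii--Langer--Fisher theory inserts the energy of a critical vortex ring into the Arrhenius formula. A half-ring at a wall has half of this energy (Langer and Reppy, 1970; see Varoquaux, 2015). For a round channel, the barriers for a straight vortex and for a centred ring were calculated in (Del Maestro and Rosenow, 2017). In these works the shape of the vortex and the Arrhenius formula are assumed.

Rigorous estimates of energy barriers between circulation classes are known for deterministic functionals (Almeida, 1999; Stern, 2018). With noise, the lifetime of the winding number was found for a one-dimensional XY chain whose inverse temperature grows at least as the logarithm of its length (Cosco and Shapira, 2021; see also Caputo, Ott and Shapira, 2024). We know of no earlier proof of a formula such as (\ref{main}) in three dimensions at fixed temperature.

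The difficulty is the following. In a capillary of length $L$ the kinetic energy of the flow exceeds the barrier by a factor of order $(L/a)\ln a$. Small thermal vortices change the free energy of the flow by a fixed fraction, so their contribution is much larger than the barrier. It has to be cancelled between the initial state and the transition state. This is done in Section \ref{short}.

\subsection{Relaxation equation with phase slips}

Lengths are measured in units of $\xi$ and velocities in units of $\hbar/m_{He}\xi$. Put
\[
\ell=\ln a,\qquad D=\{y\in\mathbb R^2:|y|\le a\},\qquad \Omega=D\cap\mathbb Z^2 .
\]
The capillary consists of the sites $(x,y)\in(\mathbb Z/L\mathbb Z)\times\Omega$ and of all lattice bonds, plaquettes and cubes whose vertices are such sites. A field is a real function on oriented bonds. The operators $\grad$, $\rot$ and $\dv=-\grad^*$ are the lattice ones. The scalar product is $(f,g)$, and $\|f\|$ is the Euclidean norm. The field $\mathbf e$ equals $1$ on axial bonds and $0$ on transverse bonds, and $1_b$ is the indicator of the bond $b$. The orthogonal projector whose kernel consists of the gradients is $\Pi$.

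Circulation is quantized, so the states are the fields $u=2\pi M+\grad\varphi$ with integer $M$. They form a countable union of parallel affine spaces. The equilibrium distribution is
\[
\mu(du)=p(u)\,du,\qquad p(u)=\mathrm{const}\cdot e^{-\beta\|u\|^2/2},
\]
where $du$ is Lebesgue measure on each of these spaces. Between phase slips
\begin{equation}\label{sde}
du=\nu\grad\dv u\,dt+\sqrt{2\nu/\beta}\,\grad dW ,
\end{equation}
with independent Wiener processes at the sites. On each bond the slips $u\to u'=u\pm2\pi1_b$ occur at the rates $\min(1,p(u')/p(u))$. The process is reversible with respect to $\mu$.

Equation (\ref{sde}) is the phase part of the relaxation Ginzburg--Landau equation. Away from the vortices and the wall its drift is $\nu\Delta u$, as in the diffusion equation of (Klimontovich, 2001).

Below, $c$ and $C$ are absolute positive constants. The symbols $O$ and $o$ refer to $a\to\infty$. They may depend on the fixed parameters, but not on the vortex configuration.

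\subsection{Short and long vortices}

Together with each of its points, $\Omega$ contains the lattice rectangle between that point and the origin. Hence it is simply connected, and its graph distance equals that of $\mathbb Z^2$.

We extend functions from $\Omega$ to $D$ by taking the value at the nearest site. The cells so obtained have areas between $c$ and $C$, and area $1$ at distance more than $2$ from the wall. The Sobolev inequality in the disc then gives
\begin{equation}\label{sob}
\|k-\mathrm{median}(k)\|\le C\|\grad k\|_1\le Ca\|\grad k\|\qquad\text{on }\Omega .
\end{equation}

A \emph{vortex} $\gamma$ is a nonzero integer function on plaquettes which has zero flux out of every cube and whose support is connected through common sites. Its length is $|\gamma|=\|\gamma\|_1$. It is \emph{short} if $|\gamma|\le\ell$ and \emph{long} otherwise. At most $C^N$ vortices of length $N$ contain a given site.

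For each short vortex there is an integer field $m_\gamma$ such that
\begin{equation}\label{prim}
\rot m_\gamma=\gamma,\qquad \|m_\gamma\|_1\le C|\gamma|^2,\qquad
m_\gamma=0\text{ beyond distance }C|\gamma|^2\text{ from }\gamma .
\end{equation}
To construct it, set the axial components equal to zero and sum $\gamma$ along the axis from the left. To the right of $\gamma$ this leaves the transverse gradient of an integer function $k(y)$, with $\|\grad k\|_1\le|\gamma|$. Subtract an integer median from $k$. By (\ref{sob}), $\|k\|_1\le\|k\|^2\le C|\gamma|^2$. Each component of the support of $k$ adjoins the projection of $\gamma$. Now replace the remaining gradient by $-k$ on one layer of axial bonds.

Two fields satisfying (\ref{prim}) differ by a gradient, since some axial line misses both supports.

Let $M_n$ equal $n$ on one layer of axial bonds and zero elsewhere. For a state $u$, split $\rot M$ into vortices, let $F$ be the family of the short ones, and define $m$ by
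\begin{equation}\label{dec}
M=M_n+m_F+m,\qquad m_F=\sum_{\gamma\in F}m_\gamma .
\end{equation}
The field $m$ is determined up to a gradient. Let $G_m$ be the set of states with given $m$. Thus $G=G_0$ consists of the states with $n$ quanta of circulation, any short vortices and no long ones.

With any field $m$, integer or real, we associate
\begin{equation}\label{notation}
q=\rot m,\quad w=2\pi\Pi m,\quad
k(y)=-\sum_{b\text{ axial over }y}m_b,\quad A=a^{-2}\sum_yk(y),
\end{equation}
and write $|q|=\|q\|_1$. In (\ref{dec}), $q$ is the set of long vortices and $w$ is their velocity field. The number $k(y)$ counts the quanta lost on the axial line through $y$, and $a^2A$ is the area swept by the long vortices. Note that $\|\grad k\|_1\le|q|$.

\subsection{Isoperimetric function of the disc}

In the unit disc, among sets of area $A$, the least length $I(A)$ of the interior boundary is attained by a circular arc orthogonal to the wall, or by a diameter (Burago and Zalgaller, 1988). An arc of curvature $\kappa>0$ has length and cuts off area
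\[
I_\kappa=\frac{2\arctan\kappa}{\kappa},\qquad
A_\kappa=\frac{\arctan\kappa}{\kappa^2}+\arctan\frac1\kappa-\frac1\kappa<\frac\pi2 .
\]
Differentiation gives $I'(A_\kappa)=\kappa$. So $I$ is concave on $[0,\pi]$, symmetric about $\pi/2$, and
\begin{equation}\label{leg}
\max_A\,[I(A)-\kappa A]=I_\kappa-\kappa A_\kappa=\Phi(\kappa)\ge\frac{I_\kappa}2\ge\frac c{1+\kappa}.
\end{equation}

\subsection{Statement of the result}\label{statement}

Start the process from $\mu_G=\mu(\,\cdot\,|G)$, and let $R(t)$ be the probability that $u(t)\in G$.

\medskip
\noindent\textbf{Theorem.} \emph{There is an absolute constant $\beta_0$ with the following property. Fix $\beta\ge\beta_0$, $\nu>0$ and $0<\kappa\le e^{\beta/20}$. Let $a\to\infty$, with integers $L$ and $n$ such that}
\[
a\le L\le a^{3/2},\qquad v=\frac{2\pi n}L=(\kappa+o(1))\frac{\ln a}{2a}.
\]
\emph{Put $\tau=\exp[\pi\beta a\ln a\,\Phi(\kappa)]$ and $\epsilon_\beta=e^{-\beta/10}$. Then, uniformly in $t$,}
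\begin{equation}\label{thm}
R(t)\to1\quad\text{for }t\le\tau^{1-\epsilon_\beta},\qquad
R(t)\to0\quad\text{for }t\ge\tau^{1+\epsilon_\beta}.
\end{equation}
\emph{The total variation distance between the distributions of $u(t)$ and $u(0)$ is $1-R(t)$. At each time $t\le\tau^{1-\epsilon_\beta}$ the volume average of the axial velocity is $(\bar\rho+o(1))v$ with probability tending to one. Here $\bar\rho$ is independent of $t$, and $|\bar\rho-1|\le2e^{-\beta/4}$.}
\medskip

The proof occupies Sections 3--5. Throughout,
\[
\delta=e^{-\beta/4},\qquad\lambda=a^{-\delta},\qquad\varepsilon=a^{-0.9}.
\]

\section{Short vortices in the moving liquid}\label{short}

\subsection{Local estimate of the projector}

Let $V_r$ be a ball of radius $r$ centred at a site. For $2<s<3$ put
\[
[f]_s^2=\sup_{V_r,\ 1\le r\le a}r^{-s}\sum_{b\subset V_r}f_b^2,
\qquad\text{so that}\quad \|f\|_\infty\le[f]_s\le Ca^{(3-s)/2}\|f\|_\infty .
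\]
We need the bound
\begin{equation}\label{mor}
[\Pi f]_s\le C_s[f]_s ,
\end{equation}
with $C_s$ independent of $a$ and $L$. We use the iteration of (Campanato, 1965) and the compactness method of (Avellaneda and Lin, 1987). Let $[f]_s=1$ and $\grad\varphi=(1-\Pi)f$. Write $\mathcal D_\varphi(r)=\sum_{b\subset V_r}(\grad\varphi)_b^2$.

First consider the largest scale. Let $\bar f$ be the axial field obtained by averaging the axial components of $f$ over each layer. Then $\Pi\bar f$ is the average of $\bar f$ along the axis. The potential $\varphi'$ of $(1-\Pi)(f-\bar f)$ can be taken with zero mean on each cross-section.

Test the equation for $\varphi'$ with $\omega^2\varphi'$, where $\omega=\exp[-c\dist(x,x_0)/a]$. By (\ref{sob}), $\|\omega\varphi'\|\le Ca\|\omega\grad\varphi'\|$. For small $c$ this gives $\|\omega\grad\varphi'\|\le C\|\omega(f-\bar f)\|$. Therefore $\mathcal D_\varphi(a)\le Ca^s$.

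Next let $\dv\grad\psi=0$ at the interior sites of $V_R$, that is, at those whose neighbours in the capillary all lie in $V_R$. There is an absolute $C_0$ such that, for each $\theta<1/100$,
\begin{equation}\label{decay}
\mathcal D_\psi(\theta R)\le C_0\theta^3\mathcal D_\psi(R)\qquad\text{if }R_0(\theta)\le R\le a/10 .
\end{equation}
To prove this, take a sequence with $R\to\infty$ and $\mathcal D_\psi(R)=R$. At a lattice point of $V_{R/4}$ outside the capillary, give $\psi$ its value at the site nearest to the mirror image of the point in the wall. This increases the energy by a bounded factor. Interpolate, subtract a constant and rescale by $R$.

A subsequence converges weakly in $H^1$ and strongly in $L^2$ on the ball of radius $1/5$. The capillary converges to the whole space, a half-space, or a round cylinder of radius at least $10$. Testing with smooth functions shows that the limit $\Psi$ is harmonic in this domain with the Neumann condition. Hence $|\nabla\Psi|\le C$ there, within radius $1/10$. Testing the lattice equation with a cutoff gives
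\[
\mathcal D_\psi(\theta R)\le C(\theta R)^{-2}\sum_{V_{2\theta R}}(\psi-\Psi(0))^2\le(C\theta^3+o(1))R,
\]
and (\ref{decay}) follows.

Finally, split $\varphi$ in $V_R$ into such a $\psi$ and a function supported on the interior sites. The energy of the latter is at most $R^s$. Thus
$\mathcal D_\varphi(\theta R)\le4C_0\theta^3\mathcal D_\varphi(R)+CR^s$.
Choose $\theta$ with $8C_0\theta^3\le\theta^s$ and iterate from $R=a/10$. We get $\mathcal D_\varphi(r)\le C_sr^s$ down to $r=R_0$, and for smaller $r$ by monotonicity. This proves (\ref{mor}).

\subsection{Dual representation}

We pass to the dual field, as in (Fr\"ohlich and Spencer, 1982; Dario and Wu, 2020). Put
\[
K=(1-\rot^*\rot/32)^{1/2},\qquad Q=2\pi\sqrt\beta\,K\Pi,\qquad h=QM_n=\sqrt\beta\,v\,\mathbf e .
\]
The absolute row sums of $\rot^*\rot$ are at most $16$. So $K$ and $K^{-2}$ are given by convergent power series and have exponentially decreasing kernels. They commute with $\Pi$.

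A kernel bounded by $C(1+\text{distance})^{-10}$ is dominated by a summable combination of translations. It is therefore bounded in all the norms used here. In particular $[Qf]_s\le C_s\sqrt\beta\,[f]_s$.

After integration over the gradients, the class of $M$ has the weight
\[
\exp(-2\pi^2\beta\|\Pi M\|^2)=\exp\Big(-\frac{\pi^2\beta}{16}\|\rot M\|^2-\frac12\|QM\|^2\Big).
\]
For a set of sites $\Gamma$ and a real field $m$, define
\[
Z_\Gamma(m)=\sum_F\exp\Big(-\frac{\pi^2\beta}{16}\sum_{\gamma\in F}\|\gamma\|^2-\frac12\|h+Qm+Qm_F\|^2\Big).
\]
The sum runs over families of short vortices having no sites in common with each other or with $\Gamma$. If $\Gamma$ is the set of sites of $q$, then
\begin{equation}\label{ratio}
\frac{\mu(G_m)}{\mu(G)}=e^{-\pi^2\beta\|q\|^2/16}\,\frac{Z_\Gamma(m)}{Z_\emptyset(0)} .
\end{equation}
With $g=Qm$, Fourier transformation of the Gaussian gives
\begin{equation}\label{dual}
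Z_\Gamma(m)=\mathrm{const}\int e^{-(B,B)/2+i(h+g,B)}\,\Xi_\Gamma(B)\,dB,
\end{equation}
\[
\Xi_\Gamma(B)=\sum_F\prod_{\gamma\in F}e^{-\pi^2\beta\|\gamma\|^2/16+i(Qm_\gamma,B)} .
\]
The function $\Xi_\Gamma$ is entire. Introduce the seminorm
\[
N(f)=\max_{\gamma\text{ short}}\frac{|(Qm_\gamma,f)|}{|\gamma|}\le C\ell\|Qf\|_\infty .
\]
If $N(\mathrm{Im}\,B)\le1$, the activity of $\gamma$ is at most $e^{-0.6\beta|\gamma|}$ in modulus. Even after multiplication by $e^{(\beta/2+4)|\gamma|}$, the activities of the vortices through one site sum to less than $1$. This is the convergence condition of the cluster expansion (Koteck\'y and Preiss, 1986; Ueltschi, 2004). It gives $\Xi_\Gamma=e^{U_\Gamma}$, where
\begin{equation}\label{cluster}
U_\Gamma(B)=\sum_{\alpha\text{ avoiding }\Gamma}c_\alpha\cos(g_\alpha,B),\qquad
\sum_{\alpha\text{ containing a given site}}|c_\alpha|e^{\beta n_\alpha/2}\le1 .
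\end{equation}
Here $\alpha$ is a connected cluster of short vortices, possibly repeated, with total length $n_\alpha$. Also $m_\alpha=\sum_{\gamma\in\alpha}m_\gamma$, $g_\alpha=Qm_\alpha$, and the $c_\alpha$ are real. Only cosines occur, by the symmetry $\gamma\to-\gamma$. We write $U=U_\emptyset$. Note that $|(g_\alpha,f)|\le n_\alpha N(f)$.

For any numbers $|t_\alpha|\le|c_\alpha|e^{10n_\alpha}$ we have
\begin{equation}\label{three}
\begin{gathered}
\sum|t_\alpha|(g_\alpha,f)^2\le\delta\|f\|^2,\qquad
\Big[\sum t_\alpha(g_\alpha,f)g_\alpha\Big]_{2.9}\le\delta[f]_{2.9},\\
\Big\|\sum t_\alpha(g_\alpha,f)\,g_\alpha\otimes g_\alpha\Big\|_{\HS}\le\delta\|f\| ,
\end{gathered}
\end{equation}
where HS denotes the Hilbert--Schmidt norm. Indeed, by (\ref{prim}) and (\ref{cluster}), the entries of $\sum|t_\alpha||m_\alpha|^{\otimes j}$, $j=2,3$, at a set of bonds of diameter $r$ are at most $Ce^{-\beta/3}(1+r)^{-20}$. The first two bounds follow from the remark on kernels, and the third from the Cauchy inequality. The factors $Q$ contribute only powers of $\beta$.

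Let $\langle\cdot\rangle$ be the average with density proportional to $e^{-\|B\|^2/2+U(B)}$. By (\ref{three}), $\|U''\|\le\delta$. So the Bakry--\'Emery criterion and the Herbst argument (see Bakry, Gentil and Ledoux, 2014) give, for real $f$,
\begin{equation}\label{herbst}
\langle e^{f-\langle f\rangle}\rangle\le\exp\big(\sup\|\nabla f\|^2\big).
\end{equation}

\subsection{Removal of the flow by a shift of the contour}

We remove the rapidly oscillating factor $e^{i(h,B)}$ from (\ref{dual}). A constant imaginary shift (McBryan and Spencer, 1977) is not accurate enough. We use a shift which depends on $B$ and solves the equation of (Helffer and Sj\"ostrand, 1994). Field-dependent contours are also used for numerical sign problems (Lawrence and Yamauchi, 2021).

Let $\mathcal L=-\Delta_B+(B-\nabla U,\nabla)$, and put
\[
\chi=\int_0^\infty e^{-t\mathcal L}(h,B)\,dt,\qquad X=\nabla\chi,\qquad Y=\nabla X,\qquad Y_\zeta=(\zeta,\nabla)Y .
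\]
The diffusion generated by $-\mathcal L$ contracts distances at the rate $1-\delta$, and all derivatives of $U$ are bounded. So the derivatives of its trajectories with respect to the initial point decay exponentially. Since $\langle B\rangle=0$, the integral converges, $\mathcal L\chi=(h,B)$, and $X$, $Y$, $Y_\zeta$ are bounded for each $a$. Differentiation gives
\begin{align*}
(1+\mathcal L)X&=h+U''X,\\
(2+\mathcal L)Y&=U''Y+YU''+U'''[X],\\
(3+\mathcal L)Y_\zeta&=U''Y_\zeta+Y_\zeta U''+Y_{U''\zeta}+U'''[\zeta]Y+YU'''[\zeta]+U'''[Y\zeta]+U''''[X,\zeta].
\end{align*}
Here square brackets denote contraction with the indicated vectors.

The operator $j(j+\mathcal L)^{-1}$ is an average over trajectories, so it does not increase the supremum of any norm. The first equation and (\ref{three}) give, for all $B$,
\begin{equation}\label{Xb}
\|X-h\|\le2\delta\|h\|,\qquad[X]_{2.9}\le2[h]_{2.9}\le C\sqrt\beta\,v\,a^{1/20}.
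\end{equation}
For large $a$ it follows that $\|X\|_\infty\le\varepsilon$ and $N(X)\le\varepsilon$. Then (\ref{three}) gives
\[
\|U'''[X]\|\le\delta\varepsilon,\qquad\|U'''[\zeta]\|_{\HS}\le\delta\|\zeta\|,\qquad
\|U''''[X,\zeta]\|_{\HS}\le\delta\varepsilon\|\zeta\| .
\]
The second and third equations now yield
\begin{equation}\label{Yb}
\|Y\|\le\varepsilon,\qquad\|Y\|_{\HS}\le\|h\|,\qquad\|Y_\zeta\|_{\HS}\le\varepsilon\|\zeta\| .
\end{equation}
Since $\|h\|^2=O(\ell^2L)$ and $L\le a^{3/2}$, we have $\varepsilon\|h\|\to0$.

Replace $B$ by $B+iX(B)$ in (\ref{dual}). The Stokes theorem permits this, because the integrand is entire and has Gaussian decay, while $X$ and $Y$ are bounded. The terms of first order in the exponent, including that of the Jacobian $\det(1+iY)$, cancel:
\[
i\big[(h,B)-(B-\nabla U,X)+\tr Y\big]=i\big[(h,B)-\mathcal L\chi\big]=0 .
\]
Thus $Z_\emptyset(0)=Z_*\langle e^S\rangle$, where $Z_*$ is the value of (\ref{dual}) for $h=g=0$, $\Gamma=\emptyset$, and
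\[
S=\tfrac12\|X\|^2-(h,X)+\sum_\alpha c_\alpha e^{i(g_\alpha,B)}(e^{-x_\alpha}-1+x_\alpha)+\tr\,[\ln(1+iY)-iY],
\]
with $x_\alpha=(g_\alpha,X)$.

The derivative of each term of $S$ along a unit vector $\zeta$ is at most $C\varepsilon\|h\|$. For the first two terms this is immediate from (\ref{Yb}). The derivative of the sum is bounded by
\[
C\sum|c_\alpha|e^{n_\alpha}|x_\alpha|\big(\varepsilon n_\alpha|(g_\alpha,\zeta)|+|(g_\alpha,Y\zeta)|\big),
\]
and we apply the Cauchy inequality and (\ref{three}). The derivative of the trace is at most $\|Y\|_{\HS}\|Y_\zeta\|_{\HS}$.

Hence $\sup\|\nabla S\|\to0$. Applying (\ref{herbst}) to multiples of the real and imaginary parts of $S$, we obtain
\begin{equation}\label{Z0}
Z_\emptyset(0)=Z_*e^{\langle S\rangle}(1+o(1)).
\end{equation}
We shall not need the value of the large constant $\langle S\rangle$.

\subsection{Local superfluid fraction}

Integration by parts gives $\langle X\rangle=\langle B\,(B,h)\rangle$. The function $U$ is invariant under axial translations and under the reflection $x\to-x$. So $Q\langle X\rangle$, like $h$, is translation invariant and odd under this reflection. Such a field is axial, and we write
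\begin{equation}\label{rho}
Q\langle X\rangle=2\pi\beta v\,\rho(y)\,\mathbf e .
\end{equation}
The function $\rho$ is the local superfluid fraction. From (\ref{Xb}), for $1\le r\le a$,
\begin{equation}\label{rhob}
\sum_y(\rho-1)^2\le4\delta^2|\Omega|,\qquad r^{-2}\sum_{|y-y_0|\le r}|\rho|\le C(a/r)^{1/20}.
\end{equation}

\subsection{Statistical weight of long vortices}

Let $H(t)=t^2/2$ for $|t|\le\lambda$ and $H(t)=\lambda|t|-\lambda^2/2$ otherwise. Define the truncated energy
\[
E=\sum_bH(w_b).
\]
Let $z_b=\sqrt\beta\max(-\lambda,\min(w_b,\lambda))$. We have $g=\sqrt\beta Kw$ and $\|Kw-w\|_1\le C|q|$. Therefore
\begin{equation}\label{zb}
\begin{gathered}
\|z\|^2\le2\beta E,\qquad (g,z)-\tfrac12\|z\|^2\ge\beta E-C\beta\lambda|q|,\\
\|g-z\|_1\le\sqrt\beta\,(E/\lambda+C|q|).
\end{gathered}
\end{equation}
By (\ref{mor}) with $s=3-\delta$, we have $N(z)=O(\ell\lambda^{1/2})\to0$.

In the integral for $Z_\Gamma(m)$ take the contour $B+iX(B)+iz$. By (\ref{cluster}), $|U_\Gamma-U|\le|\Gamma|$ on it. With $z_\alpha=(g_\alpha,z)$,
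\[
|\cosh(x_\alpha+z_\alpha)-\cosh x_\alpha-x_\alpha z_\alpha|\le Ce^{n_\alpha}(z_\alpha^2+x_\alpha^4).
\]
Hence (\ref{three}) gives
\[
\mathrm{Re}\,[U(B+iX+iz)-U(B+iX)]\le-(z,U''X)+C\delta\|z\|^2+C\varepsilon^2\|h\|^2 .
\]
The Jacobian is the same as before. Taking the modulus of the integrand, we find
\[
Z_\Gamma(m)\le Z_*\,e^{|\Gamma|+C\delta\|z\|^2+o(1)}\big\langle e^{\mathrm{Re}\,S+S_1}\big\rangle,
\]
\[
S_1=\tfrac12\|z\|^2-(g,z)-(g-z,X)-(z,h+U''X).
\]
The average of the equation for $X$ is $\langle X\rangle=h+\langle U''X\rangle$. Consequently
\[
S_1=\tfrac12\|z\|^2-(g,z)-(g,\langle X\rangle)-(g-z,X-\langle X\rangle)-(z,U''X-\langle U''X\rangle).
\]

The first two terms are estimated in (\ref{zb}). By (\ref{rho}), the third equals $2\pi\beta v\sum\rho k$. The fourth is at most $2\varepsilon\|g-z\|_1=o(E+|q|)$. The fifth has zero mean, and its gradient is at most $C\varepsilon\|z\|$. We apply (\ref{herbst}) to its sum with $\mathrm{Re}\,S$ and divide by (\ref{Z0}). The constant $\langle S\rangle$ cancels. For large $a$, every real $m$ and every $\Gamma$, this gives
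\begin{equation}\label{weight}
\frac{Z_\Gamma(m)}{Z_\emptyset(0)}\le2\exp\Big\{|\Gamma|+|q|-(1-C\delta)\beta E+2\pi\beta v\sum_y\rho(y)k(y)\Big\}.
\end{equation}
The kinetic energy of the flow does not appear in this bound.

\section{Long vortices and the barrier}

\subsection{Energy and length}

Let $m$ be an integer field with $|q|\le a\ell^2$. We bound $E$ from below by the length of the projection of the vortices, smoothed on the scale $r=\lambda a$. We adapt to the truncated energy the method of growing discs (Sandier, 1998; Jerrard, 1999) and the slicing argument of (Jerrard and Soner, 2002).

In each cube, define each component of a continuum field $\hat w$ by bilinear interpolation of $w$ from the four parallel bonds. Since $H$ is convex and $H(\sqrt t)$ is subadditive, $\int H(|\hat w|)\le E$.

In a cube with $q=0$ on all faces, $\hat w$ is the gradient of the trilinearly interpolated phase. These phases agree modulo $2\pi$ on adjacent cubes. So a contour avoiding the remaining cubes, which we call vortex cubes, has circulation in $2\pi\mathbb Z$. In a vortex cube, $|\rot\hat w|$ is at most $C$ times the sum of $|q_p|$ over its faces $p$. The function
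\[
\hat k(y)=-\frac1{2\pi}\int_0^L\hat w_x\,dx
\]
is the bilinear interpolation of $k$.

Let $\psi\ge0$ be a standard smoothing kernel of radius $r$, so that $|\nabla\psi|\le Cr^{-3}$. Fix $y_0$ with $|y_0|\le a-5r$ and centre $\psi$ at $y_0$. Let $|q|_{y_0}$ be the length of $q$ over the disc of radius $4r$ about $y_0$.

Fix also a direction in the cross-section, and let $\partial$ be the derivative along it. Cover the support of $\psi$ by parallel segments of length $4r$ in this direction, with midpoints on its perpendicular diameter. The product of a segment with the axial circle is a flat cylinder. Let $\mathcal N$ be the sum of $|q_p|$ over the faces of the cubes which meet this cylinder. The integral of $\mathcal N$ over the family of segments is at most $C|q|_{y_0}$.

Suppose first that $\mathcal N\le\lambda^{-4}$. Cover the sections of the vortex cubes by at most $\mathcal N$ discs of radius $1/\lambda$. Whenever two discs meet, replace them by one which contains both and has the sum of their radii. Between mergers, dilate all discs about their centres by a common factor. Stop when the total dilation is $a\lambda^7$. The sum of the radii is then at most $\lambda r$.

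On a circle of radius $t\ge1/\lambda$ with circulation $2\pi j$, $j\in\mathbb Z$, convexity gives
\[
\oint H(|\hat w|)\ge2\pi tH(j/t)\ge\pi|j|/t .
\]
Circulations add at mergers. So a final disc which lies in the cylinder and has circulation $2\pi j$ carries truncated energy at least $\pi|j|(1-7\delta)\ell$. Every final disc meeting the support of $\psi$ does lie in the cylinder.

The integral of $\psi\,\partial\hat k$ along the segment is, up to sign, the flux of $\psi\rot\hat w/2\pi$ through the cylinder. Replace $\psi$ on each final disc by its minimum there. We obtain
\begin{equation}\label{slice}
\Big|\int\psi\,\partial\hat k\Big|\le\frac1{\pi(1-7\delta)\ell}\iint\psi H(|\hat w|)+C\lambda r^{-2}\mathcal N .
\end{equation}

The segments with $\mathcal N>\lambda^{-4}$ fill an area at most $Cr\lambda^4|q|$. By the Sobolev inequality, on the support of $\psi$ the $L^2$ norm of $\hat k$ minus its mean is at most $C|q|_{y_0}$. Integrate by parts along these segments and use the Cauchy inequality. Their total contribution to $\partial(\psi*\hat k)(y_0)$ is at most
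\[
Cr^{-3}(r\lambda^4|q|)^{1/2}|q|_{y_0}\le C\lambda r^{-2}|q|_{y_0}.
\]

Add to this the integral of (\ref{slice}) over the other segments. The resulting bound does not depend on the direction, so it bounds $|\nabla(\psi*\hat k)(y_0)|$. Integrate it over $y_0$. For the function $\tilde k(y)=(\psi*\hat k)((1-5\lambda)y)$ on $D$ we get
\[
\pi(1-8\delta)\ell\int_D|\nabla\tilde k|\le E+o(|q|).
\]
By the coarea formula there is $t\in(\delta,1-\delta)$ such that the integer function $k^*=\lfloor\tilde k+t\rfloor$ has total variation at most $(1-2\delta)^{-1}\int_D|\nabla\tilde k|$. Denote this variation by $aP$. Then
\begin{equation}\label{EP}
E\ge\pi(1-10\delta)\,a\ell P-o(|q|).
\end{equation}

\subsection{The swept area}

We now compare $k^*$ with $k$, extended to $D$ as a piecewise constant function. Since $k$ is integer, $|k^*-k|\le2|\tilde k-k|/\delta$.

The value $\tilde k(y)$ is an average of $k$ over points within $Cr$ of $y$, with density at most $Cr^{-2}$. Integrating $\nabla k$ along segments in the convex set $D$, we find for almost every $y$
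\[
|\tilde k(y)-k(y)|\le C\int_{|y'-y|\le Cr}\frac{|\nabla k|(dy')}{|y-y'|}.
\]
The total variation of $k$ is at most $C|q|$. Summing the second bound in (\ref{rhob}) over dyadic annuli, we get
\begin{equation}\label{approx}
\int_D(1+|\rho|)\,|k^*-k|\le C\delta^{-1}r(a/r)^{1/20}|q|=o(a|q|/\ell).
\end{equation}

Put $A^*=a^{-2}\int_Dk^*$. The Sobolev inequality gives $\|k^*\|_{L^2}\le Ca(P+|A^*|)$. A sum over $\Omega$ is an integral over $D$ weighted by the inverse cell area, and this weight differs from $1$ by $O(\sqrt a)$ in $L^2$. So (\ref{approx}), the first bound in (\ref{rhob}) and the Cauchy inequality give
\begin{align}
|A^*-A|&\le o(P+|A|)+o(|q|/a\ell),\label{AA}\\
\Big|a^{-2}\sum\rho k-A\Big|&\le C\delta(P+|A|)+o(|q|/a\ell).\label{rA}
\end{align}

The function $I(\dist(\cdot,\pi\mathbb Z))$ is subadditive. Applying the isoperimetric inequality to each level set of $k^*$, we obtain $P\ge I(\dist(A^*,\pi\mathbb Z))$.

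Let $\sigma=I_\kappa/A_\kappa$, so that $\sigma\ge\kappa$. If $0\le A\le A_\kappa$, concavity of $I$ gives $P\ge\sigma(A-|A^*-A|)$. With (\ref{AA}),
\begin{equation}\label{PA}
P\ge(1-o(1))\sigma A-o(|q|/a\ell).
\end{equation}
Since $2\pi va^2=\pi a\ell(\kappa+o(1))$, it follows from (\ref{EP}) and (\ref{rA}) that
\[
(1-C\delta)E-2\pi v\sum\rho k\ge\pi a\ell\big[(1-C\delta(1+\kappa))P-\kappa A-C\delta\kappa|A|\big]-o(|q|).
\]
For $A<0$ the bracket is at least $\kappa|A|/2$. For $0\le A\le A_\kappa$ we insert (\ref{PA}) and use the relations $(\sigma-\kappa)A_\kappa=\Phi$ and $\sigma A_\kappa\le2\Phi$ from (\ref{leg}).

Now combine this with (\ref{ratio}) and (\ref{weight}), where $|\Gamma|\le4|q|$ and $\|q\|^2\ge|q|$. For $|q|\le a\ell^2$ and $A\le A_\kappa$ the result is
\begin{equation}\label{barrier}
\frac{\mu(G_m)}{\mu(G)}\le2e^{-\beta|q|/2}\times
\begin{cases}
\tau^{-(1-\epsilon_\beta/2)A/A_\kappa},&0\le A\le A_\kappa,\\
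e^{-\beta\kappa a\ell|A|},&A<0 .
\end{cases}
\end{equation}

\subsection{Energy of a vortex arc}

The arcs orthogonal both to the wall and to a fixed diameter sweep out $D$ without intersecting. Number the sites of $\Omega$ in the order in which they are swept. Let $b_j$ be the bond from $x=0$ to $x=1$ over the $j$th site, and let $a^2A_j$ be the area swept when this site is reached. Then $j=a^2A_j+O(a)$. Put
\[
m_j=-\sum_{i\le j}1_{b_i},\qquad w_j=2\pi\Pi m_j,\qquad0\le j\le|\Omega| .
\]
We have $\|\rot m_j\|_1=O(a)$. The last field, $w_{|\Omega|}=-(2\pi/L)\mathbf e$, removes one quantum of circulation. We claim that, uniformly in $j$,
\begin{equation}\label{arc}
\tfrac12\|w_j\|^2\le\pi a\ell\,[I(A_j)+o(1)].
\end{equation}

Indeed, $\|w_j\|\le\|f\|$ for every field $f=2\pi m_j+\grad\varphi$. Let $s(y)$ be the signed distance to the circle or line containing the $j$th arc, positive on the swept side. Let $\varrho$ and $\theta\in(-\pi,\pi)$ be the polar coordinates of the point $(-s(y),x-\frac12)$. Take for $\varphi$ the angle $\theta$ times a smooth cutoff in $x$, equal to $1$ for $|x|\le a/8$ and to $0$ for $|x|\ge a/4$.

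The jump of $\theta$ cancels $2\pi m_j$, so $|f|\le C/(1+\varrho)$. For $t\ge1$ there are at most $Cat^2$ sites with $\varrho\le t$. The regions $\varrho\le\ell$ and $\varrho\ge a/\ell$ therefore contribute $O(a\ln\ell)$ to $\|f\|^2$.

In the intermediate region the three bonds leaving a site contribute $(1+o(1))\varrho^{-2}$, because $|\nabla s|=1$. The exceptions are the sites with $y$ within $\ell$ of the centre of the circle, which contribute $O(\ell)$ in all. For $|s|\le a/\ell$ the level curves of $s$ have length at most $aI(A_j)+o(a)$ in $D$. Integration of $\varrho^{-2}$ now gives (\ref{arc}).

\subsection{Intermediate conclusion}

By (\ref{barrier}), every system of long vortices of length at most $a\ell^2$ which has swept the area $a^2A_\kappa$ costs a free energy of at least about $k_BT\ln\tau$. By (\ref{arc}) and (\ref{leg}), one arc can cross the whole capillary at about this cost. It remains to derive the time of decay from these static estimates.

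\section{Lifetime of the flow in a viscous medium}

\subsection{Persistence of the flow}

Let $\mathcal W$ be the set of states with $|q|\le a\ell^2$ and $A\le A_\kappa$. The diffusion (\ref{sde}) changes neither $q$ nor $A$.

A slip alters $\rot M$ on at most four plaquettes, and so changes at most $C$ members of $F$. By (\ref{prim}), it changes $|q|$ by at most $C\ell$ and $A$ by at most $C\ell^2/a^2$. Hence $\mathcal W$ can be left only from its subset $\partial\mathcal W$ on which
\[
|q|\ge a\ell^2/2\qquad\text{or}\qquad A\ge A_\kappa-C\ell^2/a^2 .
\]

We sum (\ref{barrier}) over $m$. For given $q$, the classes of $m$ are labelled by $A$, which runs through a progression with step $|\Omega|/a^2\to\pi$. Since all components of $q$ are long,
\[
\sum_{q\ne0}e^{-\beta|q|/4}\le\exp\Big(L|\Omega|\sum_{N>\ell}C^Ne^{-\beta N/4}\Big)-1=o(1).
\]
It follows that
\begin{equation}\label{well}
\frac{\mu(\mathcal W\setminus G)}{\mu(G)}=o(1),\qquad
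\frac{\mu(\partial\mathcal W)}{\mu(G)}\le\tau^{-1+\epsilon_\beta/2+o(1)} .
\end{equation}

Since $\mu$ is stationary, the distribution of $u(t)$ is at most $\mu/\mu(G)$ at all times. The total rate of slips is at most $6L|\Omega|$. So the probability of leaving $\mathcal W$ before time $t$ is at most $6L|\Omega|\,t\,\mu(\partial\mathcal W)/\mu(G)$. Together with (\ref{well}), this proves the first limit in (\ref{thm}).

\subsection{Fluctuations of the velocity}

For a real field $m$ put $m'=K^{-2}m$. Then $(Qm',QM)=\beta(w,u)$, and for real $\theta$
\[
\int e^{-\theta\beta(w,u)}d\mu_G=e^{\theta^2\|Qm'\|^2/2}\,\frac{Z_\emptyset(\theta m')}{Z_\emptyset(0)} .
\]
We have $\|m'-m\|_1\le C|q|$, and $v\sup|\rho|\to0$ by (\ref{rhob}). So (\ref{weight}) bounds this expression by
\[
2\exp\Big\{C\beta\theta^2\|w\|^2+C|\theta||q|+2\pi\beta v\theta\sum\rho k\Big\}.
\]
Suppose that $\|w\|^2=O(a\ell)$ and $|q|=O(a)$, and take $\theta=\pm a^{-1/2}$. The Chebyshev inequality gives
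\begin{equation}\label{conc}
\mu_G\Big(\Big|(w,u)+2\pi v\sum\rho k\Big|>a\sqrt\ell\Big)\le e^{-\sqrt a}.
\end{equation}

We apply this to all the fields $m_j$ and $1_b$. The potential part $(1-\Pi)u$ is centred Gaussian, with variance at most $1/\beta$ on each bond. Hence there is a set $G'\subset G$ with $\mu_G(G')\to1$ on which, for all $b$ and $j$,
\begin{equation}\label{good}
|u_b|\le a\sqrt\ell,\qquad(w_j,u)\le-\pi a\ell\kappa\,(A_j-C\delta).
\end{equation}
In the second inequality we have used (\ref{rhob}).

For $j=|\Omega|$, (\ref{conc}) says that under $\mu_G$ the average axial velocity is $\bar\rho v+o(v)$ with probability tending to one. Here $\bar\rho$ is the mean of $\rho$ over $\Omega$, and $|\bar\rho-1|\le2\delta$.

\subsection{Decay of the flow}

We use a path estimate for the Dirichlet form, the standard method applied to the chain in (Cosco and Shapira, 2021). Let $f(u)$ be the probability of being in $G$ at time $t$ when starting from $u$. Then
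\[
0\le f\le1,\qquad\int f\,d\mu=\mu(G),\qquad R(t)=\int f\,d\mu_G .
\]
By reversibility, $u(t)$ has density $f/\mu(G)$ with respect to $\mu$. So its total variation distance from $\mu_G$ is $1-R(t)$. The assertion about the average velocity at times $t\le\tau^{1-\epsilon_\beta}$ follows.

The Dirichlet form of the process is
\[
\mathcal E(f)=\frac\nu\beta\int\Big\|\dv\frac{\partial f}{\partial u}\Big\|^2d\mu
+\sum_b\int\min\big(p(u),p(u-2\pi1_b)\big)\big[f(u)-f(u-2\pi1_b)\big]^2du .
\]
The spectral theorem gives $\mathcal E(f)\le\mu(G)/t$.

Join $u\in G'$ to $u+w_{|\Omega|}$ through the states $u+w_j$. The $j$th step consists of the slip $-2\pi1_{b_j}$, followed by the straight displacement $2\pi(1-\Pi)1_{b_j}$. This displacement is the gradient of a function of norm at most $a^C$. By (\ref{arc}), (\ref{good}) and (\ref{leg}),
\[
\tfrac12\|u+w_j\|^2-\tfrac12\|u\|^2\le\pi a\ell\,[I(A_j)-\kappa A_j+C\delta\kappa+o(1)]
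\le\pi a\ell\,\Phi(\kappa)(1+\epsilon_\beta/4).
\]
The next slip adds at most $2\pi(\|u\|_\infty+\|w_j\|)+2\pi^2=o(a\ell)$ to the energy. On each straight part the energy is convex. Thus the density $p$ is at least $\tau^{-1-\epsilon_\beta/2}p(u)$ on the whole path.

The displacements do not depend on $u$, and so preserve $du$. The Cauchy inequality along the path therefore gives
\[
\int_{G'}\big[f(u)-f(u+w_{|\Omega|})\big]^2d\mu\le O(a^C)\,\tau^{1+\epsilon_\beta/2}\,\mathcal E(f).
\]
At the end of the path the energy has fallen by at least $\kappa a\ell$. Hence
\[
\int_{G'}f(u+w_{|\Omega|})\,d\mu\le e^{-\beta\kappa a\ell}\int f\,d\mu=e^{-\beta\kappa a\ell}\mu(G).
\]
Combining these estimates, we find
\[
R(t)\le\mu_G(G\setminus G')+e^{-\beta\kappa a\ell}+\big[O(a^C)\,\tau^{1+\epsilon_\beta/2}/t\big]^{1/2}.
\]
This gives the second limit in (\ref{thm}) and completes the proof of the theorem.

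\subsection{Critical velocity and flicker noise}

The function $\Phi$ decreases strictly from $2$ to $0$, since $\Phi'(\kappa)=-A_\kappa$. So, within the range of the theorem, an observation time $t$ determines a critical velocity $u_C(t)$ by
\begin{equation}\label{uc}
\Phi\Big(\frac{u_C}{v_F}\Big)=\frac{2\ln t}{\ln\tau_0},\qquad\ln\tau_0=2\pi\beta a\ln a .
\end{equation}
Slower flows survive for the time $t$ and faster ones do not. The uncertainty is a factor $(1\pm\epsilon_\beta)^{-1}$ on the right side of the first equation.

For large $\kappa$ we have $\Phi=\pi/2\kappa+O(\kappa^{-2})$, so that $\ln\tau\approx\pi^2\beta\ln^2a/4v$. This is the half-ring barrier of the nucleation theory. For small $\kappa$ we have $\Phi=2-\pi\kappa/2+O(\kappa^2)$, and (\ref{uc}) becomes
\begin{equation}\label{log}
u_C(t)\approx\frac4\pi\,v_F\Big(1-\frac{\ln t}{\ln\tau_0}\Big).
\end{equation}

The factor in parentheses has the form of the residual correlation in (Klimontovich, 2001). Here it describes the threshold velocity, and the calculated time $\tau_0$ takes the place of the external parameter $\tau_{life}$. It comes from the dependence of the barrier on the velocity and needs no flicker noise. A logarithmic dependence on time is known from experiments on persistent currents (Kukich, Henkel and Reppy, 1968).

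\section{Conclusion}

We collect the static and the dynamic results separately.

\textbf{1. Thermodynamics of the moving liquid.}

At fixed low temperature the contribution of short vortices to the free energy of the flow cancels from the barrier, as (\ref{weight}) shows. The barrier is determined by the isoperimetric function of the cross-section. It is reached on an arc of radius $a\,v_F/v$ which meets the wall at right angles. To logarithmic accuracy, the straight vortex and the centred ring both overestimate it for every $v/v_F>0$.

\textbf{2. Hydrodynamics of the flow.}

For every fixed viscosity, the distribution of the whole velocity field is asymptotically unchanged up to the time $\tau^{1-\epsilon_\beta}$, and the initial state is lost by the time $\tau^{1+\epsilon_\beta}$. The single function $\Phi$ describes the passage from a vortex on a diameter to a half-ring at the wall. The scale of the critical velocity is $v_F$, which exceeds the estimate $\hbar/m_{He}d$ by the factor $\ln(d/\xi)$.

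These results are proved for the lattice phase model and concern the loss of the initial state. We have not determined the subsequent evolution, nor the exponentially small correction to the coefficient $\beta$ in (\ref{main}).

\section{References}

\begin{enumerate}\setlength{\itemsep}{0pt}
\item Almeida L. (Nonlinearity 12 (1999) 1389).
\item Anderson P.W. (Rev. Mod. Phys. 38 (1966) 298).
\item Avellaneda M., Lin F.-H. (Comm. Pure Appl. Math. 40 (1987) 803).
\item Bakry D., Gentil I., Ledoux M. Analysis and Geometry of Markov Diffusion Operators (Springer, Cham, 2014).
\item Burago Yu.D., Zalgaller V.A. Geometric Inequalities (Springer, Berlin, 1988).
\item Campanato S. (Ann. Mat. Pura Appl. 69 (1965) 321).
\item Caputo P., Ott S., Shapira A. Relaxation time and topology in 1D $O(N)$ models (arXiv:2407.12610, 2024).
\item Cosco C., Shapira A. Topologically induced metastability in a periodic XY chain (J. Math. Phys. 62 (2021); arXiv:2001.07950).
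\item Dario P., Wu W. Massless phases for the Villain model in $d\ge3$ (arXiv:2002.02946, 2020).
\item Del Maestro A., Rosenow B. Dissipation in mesoscale superfluids (arXiv:1704.01968, 2017).
\item Feynman R.P. (Prog. Low Temp. Phys. 1 (1955) 17).
\item Fr\"ohlich J., Spencer T. (Comm. Math. Phys. 83 (1982) 411).
\item Helffer B., Sj\"ostrand J. (J. Stat. Phys. 74 (1994) 349).
\item Iordanskii S.V. (Sov. Phys. JETP 21 (1965) 467).
\item Jerrard R.L. (SIAM J. Math. Anal. 30 (1999) 721).
\item Jerrard R.L., Soner H.M. (Calc. Var. 14 (2002) 151).
\item Kapitza P.L. (Nature 141 (1938) 74).
\item Klimontovich Yu.L. To phenomenological theory of superfluidity. Superfluidity -- viscousless flow in viscous medium (arXiv preprint, January 2001).
\item Koteck\'y R., Preiss D. (Comm. Math. Phys. 103 (1986) 491).
\item Kukich G., Henkel R.P., Reppy J.D. (Phys. Rev. Lett. 21 (1968) 197).
\item Langer J.S., Fisher M.E. (Phys. Rev. Lett. 19 (1967) 560).
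\item Langer J.S., Reppy J.D. (Prog. Low Temp. Phys. 6 (1970) 1).
\item Lawrence S., Yamauchi Y. (Phys. Rev. D 103 (2021) 114509).
\item McBryan O.A., Spencer T. (Comm. Math. Phys. 53 (1977) 299).
\item Sandier E. (J. Funct. Anal. 152 (1998) 379).
\item Stern D. Mountain pass energies between homotopy classes of maps (arXiv:1809.03361, 2018).
\item Ueltschi D. (Moscow Math. J. 4 (2004) 511).
\item Varoquaux E. (Rev. Mod. Phys. 87 (2015) 803).
\item Villain J. (J. Physique 36 (1975) 581).
\end{enumerate}

\end{document}
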